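\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Rem}[thm]{Remark}
\newenvironment{rem}{\begin{Rem}\rm}{\end{Rem}}
\def\proof{\par\noindent{\bf Proof:}\ \ }
\def\qed{~\hfill$\square$\medbreak}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\A{{\mathbb A}}
\def\fa{{\mathfrak a}}\def\fc{{\mathfrak c}}\def\fd{{\mathfrak d}}\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}\def\fm{{\mathfrak m}}\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}\def\fs{{\mathfrak s}}\def\fu{{\mathfrak u}}
\def\fZ{{\mathfrak Z}}
\def\cF{{\cal F}}\def\cL{{\cal L}}\def\cT{{\cal T}}
\def\oC{{}^\circ{\cal C}}
\def\ga{\alpha}\def\gl{\lambda}\def\gL{\Lambda}\def\gs{\sigma}\def\gD{\Delta}\def\gd{\delta}
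\def\Ad{{\rm Ad}}\def\ad{{\rm ad}\,}\def\End{{\rm End}}\def\Re{{\rm Re}\,}\def\rk{{\rm rank}\,}
\def\dn{^\downarrow}\def\dv{\,\cdot\,}
\def\inp#1#2{\langle #1,#2\rangle}

\begin{document}
\title{Plancherel formula and discrete series\\ for vector bundles on a reductive symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
A Plancherel formula is established for all algebraic homogeneous vector bundles over a
reductive symmetric space, in particular for all tensor bundles. These bundles are in general
not unitary, and the Eisenstein integrals in the formula may have poles on the unitary axis.
The formula is used to determine the semisimple symmetric spaces on which some homogeneous
bundle has discrete series. The only obstruction is a Riemannian factor of unequal rank.
\end{abstract}
\tableofcontents

\section*{Introduction}
The spectral theory of functions on a reductive symmetric space $X=G/H$ rests on two theorems.
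The Plancherel formula of Delorme \cite{Del} and of van den Ban and Schlichtkrull \cite{BSpl}
builds $L^2(X)$ out of the discrete series of Levi subspaces. The theorem of Flensted-Jensen
\cite{FJ} and Oshima and Matsuki \cite{OM} says that discrete series exist if and only if
$\rk G/H=\rk K/K\cap H$, where $K$ is maximal compact. Here we prove counterparts of both
theorems for differential forms, tensor fields and sections of other homogeneous bundles.

If $H$ is not compact, such a bundle usually has no invariant positive metric. The
representation of $G$ is then not unitary and the Casimir operator is not self-adjoint, so no
general principle provides a spectral decomposition. We show that one exists nevertheless.
We also show that the rank condition disappears: {\em every} irreducible non-Riemannian
semisimple symmetric space has discrete series in a bundle of vector valued forms. This includes
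$SL(n,\R)/SO(p,q)$ for $pq>0$ and all complex semisimple groups.

Earlier Plancherel theorems concern unitary bundles: see Camporesi \cite{Cam} for compact $H$,
Bang-Jensen and Ditlevsen \cite{BD} for line bundles on the hyperboloid, and \cite{DKKS} for the
theory of real spherical spaces. For non-unitary bundles, the notion of square integrability
used below goes back to Rawnsley, Schmid and Wolf \cite{RSW}. They, and later Barchini and Zierau
\cite{BZ}, constructed square integrable harmonic forms on indefinite K\"ahler symmetric spaces.
Harmonic spinors were constructed by Mehdi and Zierau \cite{MZ}. These papers study particular
representations, and we know of no general completeness theorem for non-unitary bundles. Our main
inputs are the vanishing theorem and the induction of relations of van den Ban and Schlichtkrull
\cite{BSfam}, with their inversion formula \cite{BSfi} and residue calculus \cite{BSres}.

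We now describe the results more precisely. Let $\eta$ be a finite dimensional representation of
$H$. We call it algebraic if it is a direct summand in the restriction of a suitable
representation $F$ of $G$ (Definition \ref{d:alg}). As usual, $K$-finite sections are handled as
$\tau$-spherical sections, with $\tau$ a finite dimensional representation of $K$. A check marks
objects attached to $(\tau^*,\eta^*)$, and $\inp f{\check f}$ is the invariant pairing given by
integration over $X$. Each standard parabolic subgroup $Q$ has a split component $\fa_Q$ and a
Levi subspace $X_Q$. The first main result is Theorem \ref{t:pl}.

\medbreak\noindent{\bf The Plancherel formula.\ }{\sl Let $\eta$ be algebraic. Then, for
compactly supported smooth spherical sections $f$ and $\check f$,
$$
\inp f{\check f}=\sum_Q t_Q\sum_i\int_{\epsilon_Q+i\fa_Q^*}
\inp{E_Q(\phi_{Q,i}:\nu)}{\check f}\,\inp f{\check E_Q(\check\phi_{Q,i}:-\nu)}\,d\nu .
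$$
Here $t_Q$ is a solid angle and $\epsilon_Q$ is arbitrarily small. The $\phi_{Q,i}$ and
$\check\phi_{Q,i}$ are finitely many tempered generalized eigensections on $X_Q$, with real
infinitesimal characters. Away from the thresholds of the continuous spectrum of $X_Q$ they are
dual bases of the square integrable generalized eigensections. The Eisenstein integrals $E_Q$
induced from them are tempered for imaginary $\nu$. Each term defines a $(\fg,K)$-invariant
pairing.}
\medbreak
The shift by $\epsilon_Q$ and the exception at thresholds are both unavoidable, already for
spinors on the two dimensional de Sitter space (Remark \ref{r:ds}). The second main result is
Theorem \ref{t:crit}.

\medbreak\noindent{\bf The existence theorem.\ }{\sl Let $G$ be connected semisimple and $H$
connected. Some homogeneous vector bundle over $G/H$ has discrete series if and only if every
Riemannian factor $G_1/K_1$ of non-compact type satisfies $\rk G_1=\rk K_1$.}
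\medbreak
The infinitesimal characters that we obtain are described by an eigenvalue problem of Horn's
type, see Theorem \ref{t:ex}. For the group $SL(2,\C)$ they are given by the side lengths of
quadrilaterals. We do not obtain a classification of all discrete series.

Sections \ref{s:not} and \ref{s:sc} contain notation and the results quoted from the scalar
theory. The bundle of $F$ is trivial, so its sections may be expanded as functions. That
expansion does not solve the problem: it refers to another action of the Casimir operator, it
does not preserve the summand $\eta$, and its terms are not tempered as sections. In Section
\ref{s:eis} we show that the eigenfunctions for the two actions are related by an invertible
difference operator in the spectral parameter. In Section \ref{s:ind} this yields induction of
relations for bundles. Section \ref{s:est} gives uniform estimates, and in Section \ref{s:pl} the
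Plancherel formula is derived, following the pattern of \cite{BSfi}. In Section \ref{s:ds} we
apply it to a Thom form. We construct a linear functional that is non-zero on this form and
vanishes on its continuous part.

\section{Basic notation, spherical sections}\label{s:not}
Let $G$ be a real reductive group of Harish-Chandra's class, $\gs$ an involution of $G$, and $H$
an open subgroup of $G^\gs$. Fix a Cartan involution $\theta$ that commutes with $\gs$, with fixed
group $K$. Let $\fg=\fk\oplus\fp=\fh\oplus\fq$ be the eigenspace decompositions for $\theta$ and
$\gs$, and put $\fs=\fp\cap\fq$. Let $\fa\subset\fs$ be maximal abelian, with root system
$\Sigma$, Weyl group $W$, simple roots $\gD$, chamber $A^+$ and half sum $\rho$. We assume that
$\gD$ spans $\fa^*$; in general $X$ is the product of such a space and a vector group. The basis
of $\fa$ dual to $\gD$ is $\{\varpi_\ga\}$. {\em Generic} means outside a countable union of
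hyperplanes.

Fix an invariant symmetric form on $\fg$ that is preserved by $\gs$ and $\theta$, positive on
$\fp$ and negative on $\fk$. Let $\fZ$ be the center of $U(\fg)$ and $\Omega\in\fZ$ the Casimir
element. Choose a $\theta$-stable Cartan subalgebra $\fc\supset\fa$, with complex Weyl group
$W_\fc$, and identify $\fc_\R=i(\fc\cap\fk)+\fc\cap\fp$ with its dual. We write $z(\gL)$ for the
value at $z\in\fZ$ of the infinitesimal character $\gL$. This character is {\em real} if
$\gL\in\fc_\R$. It lies {\em on a wall} if an element of $W_\fc\gL$ vanishes on some $\varpi_\ga$.

\begin{defi}\label{d:alg}
A representation $\eta$ of $H$ is called algebraic if it is a direct summand of $F|_H$, where $F$
is a representation of $G$ on a finite dimensional Hilbert space on which $K$ acts unitarily and
$\fp$ symmetrically.
\end{defi}
This class is closed under duals and tensor products and contains $\fq$. For algebraic $G$ and
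$\gs$ it contains all algebraic representations of $H$.

A section is a function $f:G\to V_\eta$ with $f(gh)=\eta(h)^{-1}f(g)$. Fix a $K\cap H$-invariant
norm on $V_\eta$. For $x=k\exp(Y)H$, with $k\in K$ and $Y\in\fs$, put
$$
|f|(x)=\|f(k\exp Y)\|,\qquad |x|=|Y|,\qquad \rho(x)=\rho(Y^+):=\tfrac14{\rm tr}\,|\ad Y|.
$$
The sections with $|f|\in L^2(X)$ form a Hilbert space on which $G$ acts by bounded operators.
Indeed, the last component of $g$ in $G=K\exp(\fs)\exp(\fp\cap\fh)$ is given by the nearest point
projection of $g^{-1}K$ to $HK/K$, and this projection does not increase distances. We say that
the bundle {\em has discrete series} if this space contains a non-zero smooth section that is
$K$-finite and $\fZ$-finite.

A {\em spherical section} is a function $f:G\to V_\tau\otimes V_\eta$ with
$f(kgh)=(\tau(k)\otimes\eta(h)^{-1})f(g)$. Let $N=N_K(\fa)$, and let $\oC$ be the finite
dimensional space of functions on $N$ that obey this rule for $k\in Z_K(\fa)$ and $h\in N\cap H$.
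A spherical section over the open dense set $X_+=KA^+NH$ is determined by its radial part
$$
f\dn:A^+\to\oC,\qquad f\dn(a)(v)=j(a,v)^{1/2}f(av).
$$
Here $j$ is the Jacobian of the polar decomposition. It equals $a^{2\rho}$ times a product of
factors $1\pm a^{-2\ga}$, $\ga>0$. We pair $\oC$ with its checked version by summation over
$Z_K(\fa)\backslash N/N\cap H$, and normalize $dx$ so that
$\inp f{\check f}=\int_{A^+}(f\dn,\check f\dn)\,da$.

Standard parabolic subgroups $Q$ correspond to subsets $\gD_Q\subset\gD$. We write
$Q=M_QA_QN_Q$, where $\fa_Q\subset\fa$ is the common kernel of $\gD_Q$ and
$\fm_Q\cap\fa={}^*\fa_Q$ is its orthocomplement. Let $\Sigma_Q$ and $W_Q$ be generated by $\gD_Q$,
and put $W^Q=\{s\in W\mid s\gD_Q\subset\Sigma^+\}$. The Levi subspace $X_Q$ is the disjoint union
of the symmetric spaces $M_QvH/H$, for $v\in (N\cap M_Q)\backslash N/N\cap H$. The bundle
restricts to an algebraic bundle over $X_Q$, with the same space $\oC$. Objects attached to $X_Q$
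carry a superscript $Q$.

For $Z\in\fg$ let $Z^Lf(g)$ and $Z^Rf(g)$ be the derivatives at $t=0$ of $f(e^{tZ}g)$ and
$f(ge^{tZ})$. We extend $L$ to an anti-homomorphism and $R$ to a homomorphism of $U(\fg)$. They
agree on $\fZ$. A {\em covariant operator} is a sum of compositions of constant $K\times H$-maps
and of the gradients $f\mapsto(Z\mapsto Z^Lf)$ and $f\mapsto(Z\mapsto Z^Rf)$. The gradients
replace $\tau$ by $\tau\otimes\fg^*$ and $\eta$ by $\eta\otimes\fg^*$, respectively. Covariant
operators include $\fZ$, commute with $\fZ$, and have covariant transposes. We call $f$
{\em tempered} if $|Df|(x)=O(e^{-\rho(x)+\gd|x|})$ for all covariant $D$ and all $\gd>0$.

Let $v\in N$, $\gs_v=\Ad(v)\gs\Ad(v)^{-1}$ and $Z\in\fg_\ga$. Every smooth section satisfies
\begin{equation}\label{e:basic}
a^\ga Z^Lf(av)+a^{-\ga}(\gs_vZ)^Lf(av)=-\eta\big(\Ad(v)^{-1}(Z+\gs_vZ)\big)f(av),
\end{equation}
because $a^\ga Z^L=(\Ad(v)^{-1}Z)^R$ at the point $av$.

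Let $\A$ denote the collection of formal sums $T=\sum_\mu a^\mu T_\mu(\partial)$, where $\mu$ runs
through finitely many translates of $-\N\gD$ in $\fa^*$, and the $T_\mu$ are rational functions on
$\fa_\C^*$ with values in the linear maps between spaces $\oC$. Composition and transposition are
defined by $T(\partial)a^\mu=a^\mu T(\partial+\mu)$ and $(a^\mu T(\partial))^t=T(-\partial)^ta^\mu$.
We write $Ta^\gl=\sum a^{\gl+\mu}T_\mu(\gl)$.

\begin{lemma}\label{l:rad}
\begin{enumerate}
\item[\rm(a)] A covariant operator $D$ has a radial part $D\dn\in\A$. It is a differential
operator whose coefficients are power series in the $a^{-\ga}$, $\ga\in\gD$, convergent on $A^+$.
Its term with $\mu=0$ is denoted by $D[\partial]$.
\item[\rm(b)] For $z\in\fZ$, the terms of $z\dn$ with $\mu\in\Z\gD_Q$ form the radial part on
$X_Q\times A_Q$ of the Harish-Chandra image of $z$ in $\fZ(\fm_Q)\otimes S(\fa_Q)$.
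\item[\rm(c)] If $\eta$ is algebraic, then $\oC$ is a direct sum of subspaces $\oC[\gL]$, with
$\gL\in\fc_\R$ orthogonal to $\fa$, on which $z[\gl]$ is the scalar $z(\gL+\gl)$.
\end{enumerate}
\end{lemma}
\proof For (a) it suffices to treat the gradients. The centralizer of $\fa$ is spanned by $\fa$
and its intersections with $\fk$ and $\Ad(v)\fh$, so it acts with constant coefficients. For
$\ga>0$ the space $\fg_\ga$ is spanned by elements $Z$ with $\gs_vZ=\pm\theta Z$. Solve
(\ref{e:basic}) together with $(Z+\theta Z)^Lf=\tau(Z+\theta Z)f$. This expresses $Z^Lf$ as
$a^{-\ga}$ times a power series applied to $f$. The derivative $(\theta Z)^Lf$ and the right
derivatives follow from it.

Modulo $U(\fg)\fn_Q$, the element $z$ equals its Harish-Chandra image conjugated by the
character $a^\rho$ of $A_Q$. The factor $j^{1/2}$ undoes this conjugation. By the computation
above, $U(\fg)\fn_Q$ only contributes terms with $\mu\notin\Z\gD_Q$. This proves (b).

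For minimal $Q$ the space $X_Q$ is compact and $\fm_Q\cap\fp$ acts trivially on it. The
$K\cap M_Q$-finite sections over $X_Q$ embed in $C^\infty(X_Q)\otimes F$. Hence they form a direct
sum of finite dimensional irreducible $\fm_Q$-modules with real infinitesimal characters. Now (c)
follows from (b).\qed

\section{Results from the scalar theory}\label{s:sc}
A {\em real root hyperplane} is given by $\inp\gl\ga=c$, with $\ga\in\Sigma^+$ and $c\in\R$. A
locally finite family of them is {\em bounded below} if the numbers $c$ are. Let $\Pi$ be the set
of products of the functions $\inp\gl\ga-c$. The measure on $i\fa_Q^*$ is $(2\pi)^{-\dim\fa_Q}$
times the Euclidean one.

We use Laurent functionals on ${}^*\fa_{Q\C}^*$ with real support \cite[\S10]{BSfam}. A Laurent
functional at $\gl_0$ acts on germs with poles along $\Sigma_Q$-hyperplanes. On germs with a given
denominator $p$ it has the form $\varphi\mapsto u(p\varphi)(\gl_0)$, with $u$ a constant
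coefficient differential operator. For given $p$, every $u$ occurs \cite[Lemma 10.5]{BSfam}. A
general Laurent functional is a finite sum of these. When applied to functions with values in the
linear maps on $\oC$, it is understood to have coefficients in $\oC$.

In this section $\eta$ is trivial. We write $e^\circ(\gl)$ for the normalized Eisenstein
integral, a linear map from $\oC$ to smooth spherical functions, and
$\cF_0f(\gl)=\int_X\check e^\circ(-\gl:x)^tf(x)\,dx$. The following facts are known.
\begin{enumerate}
\item[(S1)] \cite{B87}. The radial part of a smooth $\fZ$-finite spherical function is a finite
sum of exponential polynomials times power series in the $a^{-\ga}$, convergent on $A^+$. There is
an $r$ such that all left derivatives of the function are $O(e^{r|x|})$.
\item[(S2)] \cite{BSexp}, \cite[\S\S2--3]{BSfi}, \cite[\S14]{BSfam}. On $X_+$ we have
$e^\circ=\sum_{s\in W}e_{+,s}$, where $e_{+,s}(\gl)=e_+(s\gl)c(s:\gl)$ and $c(1:\gl)=1$. Here
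$e_+(\gl)\dn$ is $a^\gl$ times a power series with constant term $1$, and
$\Omega e_+(\gl)=e_+(\gl)\Omega[\gl]$. Laurent functionals may be applied to the series term by
term. All poles lie on a locally finite family of real root hyperplanes, which is bounded below
for $e_+(\gl)$ and $e^\circ(-\gl)$. Moreover, $\cF_0f(s\gl)=c(s:\gl)\cF_0f(\gl)$.
\item[(S3)] \cite{B92}, \cite[\S4]{BSfi}. If $\Re\gl$ stays in a bounded set, there are
$p\in\Pi$ and $r$ such that $|p(\gl)u^Le^\circ(\gl)|(x)\le C_u(1+|\gl|)^{n_u}e^{r|x|}$ for all
$u\in U(\fg)$. Also $p(\gl)e_+(\gl)$ grows polynomially in $\gl$, locally uniformly on $X_+$, and
$p\,\cF_0f$ decreases rapidly for $f\in C_c^\infty$.
\item[(S4)] \cite[Thm.\ 4.7]{BSfi}. For $f\in C_c^\infty$ and $\gl_*$ far in the negative chamber,
$f=\int_{\gl_*+i\fa^*}e_+(\gl)\cF_0f(\gl)\,d\gl$ on $X_+$. (Our measure absorbs the factor $|W|$.)
\item[(S5)] Vanishing theorem, \cite[Cor.\ 9.16, Lemma 14.3]{BSfam}. Let $T_s$ be meromorphic
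$\oC$-valued functions with $T_1=0$. If $\sum_se_+(s\gl)T_s(\gl)$ extends smoothly to $X$ for
$\gl$ outside an analytic hypersurface, then it is zero.
\item[(S6)] Globality, \cite[Lemma 14.5, Prop.\ 13.9]{BSfam}. Let $f$ be a value of $e^\circ$, or
the image of $e^\circ$ under a Laurent functional on $\fa_\C^*$. Then the coefficients in the
expansion of $f(mav)$ in $a\in A_Q$ extend smoothly to $X_Q$.
\item[(S7)] Induction of relations, \cite[Thm.\ 16.1]{BSfam}. If $\cL[e_+^Q]=0$, then
$\cL[e_{+,s}(\dv+\nu)]=0$ for all $s\in W^Q$, as a meromorphic identity in $\nu\in\fa_{Q\C}^*$.
\end{enumerate}
By the exponents of $f$ we mean those of $f\dn$. A leading coefficient along $Q$ is obtained by
collecting the terms of $f\dn$ whose exponents have the given restriction to $\fa_Q$, see
\cite[Thm.\ 3.5]{BSfam}.

Finally, let $t_Q$ be the proportion of the unit ball of $\fa_Q^*$ that lies in the positive
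chamber $\fa_Q^{*+}$. Solid angles form a $W$-invariant residue weight, and the weight induced on
$\Sigma_Q$ is again given by solid angles. For this weight, \cite[\S3]{BSres} gives the following.
\begin{enumerate}
\item[(R)] Let $\varphi$ be meromorphic on $\fa_\C^*$, with poles on a family of real root
hyperplanes that is bounded below. Suppose that on each vertical strip some $p\varphi$, $p\in\Pi$,
decreases rapidly. Then, for all sufficiently small $\epsilon_Q\in\fa_Q^{*+}$,
$$
\int_{\gl_*+i\fa^*}\varphi\,d\gl=\sum_Qt_Q\int_{\epsilon_Q+i\fa_Q^*}
R_Q\Big[\sum_{s\in W^Q}\varphi(s(\dv+\nu))\Big]\,d\nu .
$$
The functional $R_Q$ depends only on the Euclidean root system $\Sigma_Q$ with its basis $\gD_Q$.
On functions with poles in a fixed family that is bounded below, it is a Laurent functional with
support in the cone $-\R_{\ge0}\gD_Q$.
\end{enumerate}

\section{Eisenstein integrals for bundles}\label{s:eis}
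In Sections \ref{s:eis}--\ref{s:pl} the representation $\eta$ is algebraic.

\begin{lemma}\label{l:Phi}
There is a unique $\Phi=\sum_{\xi\in\N\gD}a^{-\xi}\Gamma_\xi(\partial)\in\A$ with $\Gamma_0=1$ and
$\Omega\dn\Phi=\Phi\,\Omega[\partial]$. It satisfies $\check\Phi^t=\Phi^{-1}$ and
$D\dn\Phi=\Phi\,D[\partial]$ for covariant $D$. The poles of the $\Gamma_\xi$ lie on real root
hyperplanes.
\end{lemma}
\proof For $\mu\ne0$ and generic $\gl$, the map $T\mapsto\Omega[\gl+\mu]T-T\Omega[\gl]$ is
invertible, by Lemma \ref{l:rad}(c). This determines the $\Gamma_\xi$ recursively. It also shows
that an element of $\A$ which intertwines the operators $\Omega[\partial]$ equals its term with
$\mu=0$. Apply this to $\Phi^{-1}D\dn\Phi$, and to $\check\Phi^t\Phi$, using
$(\check\Omega\dn)^t=\Omega\dn$.

The last assertion is proved by induction on $\xi$. Let $\Gamma$ be the component of $\Gamma_\xi$
from $\oC[\gL]$ to $\oC[\gL']$. For each $z\in\fZ$, the equation $z\dn\Phi=\Phi\,z[\partial]$
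expresses $(z(\gL'+\gl-\xi)-z(\gL+\gl))\Gamma(\gl)$ through earlier coefficients. Hence a new
irreducible component of the polar set lies in
$$
\{\gl\in\fa_\C^*\mid w\gl-\gl=\gL'-w\gL-\xi\}
$$
for some $w\in W_\fc$. This set is empty if $w$ fixes $\fa$ pointwise, since $\xi\neq0$. So it is
a real hyperplane, parallel to the fixed space of $w$ in $\fa^*$. The fixed space of $w$ in
$\fc_\R$ is an intersection of root hyperplanes, and the non-zero restrictions of roots to $\fa$
belong to $\Sigma$.\qed

Suppose first that $\eta=F|_H$. Then $\tilde f(gH)=(1\otimes F(g))f(g)$ identifies spherical
sections with $\tau\otimes F$-spherical functions. We identify the two spaces $\oC$ in the same
way. Then $\tilde f\dn=a_Ff\dn$, where $a_F=1\otimes F(a)$ is a finite sum in $\A$. Let $\Phi_0$
be the element of Lemma \ref{l:Phi} for functions, so that $e_+(\gl)\dn=\Phi_0a^\gl$.

\begin{lemma}\label{l:J}
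The element $J=\Phi_0^{-1}a_F\Phi=\sum a^\mu J_\mu(\partial)$ is a finite sum, and so is
$J^{-1}=\check J^t$. Their coefficients have poles only on real root hyperplanes.
\end{lemma}
\proof Define $z_k\in\fZ$ by $\sum_kT^kz_k(\gL)=\prod_{\gamma}(T-\Omega(\gL+\gamma))$, where
$\gamma$ runs through the weights of $F$. Kostant's identity \cite{Kos} for tensor products with
$F$ says that $\sum_k\Omega^k\widetilde{z_kf}=0$ for all $f$. Take radial parts and use Lemma
\ref{l:Phi}. We find that the component of $J_\mu(\gl)$ from $\oC[\gL]$ to $\oC[\gL']$ is
annihilated by
$$
\prod_\gamma\big(\Omega(\gL'+\gl+\mu)-\Omega(\gL+\gl+\gamma)\big).
$$
This polynomial in $\gl$ is non-zero unless $\mu$ is the restriction of some $\gamma$ to $\fa$.
Thus $J$, and likewise $\check J$, is a finite sum. The rest follows from Lemma \ref{l:Phi}.\qed

We define the Eisenstein integral $E^\circ$ and the partial Eisenstein integrals $E_{+,s}$ by
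\begin{equation}\label{e:defE}
\tilde E^\circ(\gl)=\sum_\mu e^\circ(\gl+\mu)J_\mu(\gl),\qquad
\tilde E_{+,s}(\gl)=\sum_\mu e_{+,s}(\gl+\mu)J_\mu(\gl).
\end{equation}
Then $E_+:=E_{+,1}$ has radial part $\Phi a^\gl$. Put
$\cF f(\gl)=\int_X\check E^\circ(-\gl:x)^tf(x)\,dx$. The statements on poles in (S2), the
estimates (S3) and the globality (S6) carry over to these objects directly from (\ref{e:defE}).
So does (S1), since $\tilde f$ is $\fZ$-finite if $f$ is, by \cite{Kos}.

\begin{lemma}\label{l:van}
Let $g(\gl)=\sum_{s\in W,\,\mu\in\fa^*}E_+(s(\gl+\mu))T_{s,\mu}(\gl)$ be a finite sum with
meromorphic coefficients, which extends smoothly to $X$ for $\gl$ outside an analytic
hypersurface. If the terms with $s=1$ are absent, then $g=0$.
\end{lemma}
\proof By (\ref{e:defE}), $\tilde g$ is a sum of the same form with $e_+$ in place of $E_+$. The
terms with a given $\mu$ are annihilated by $\prod_\gL(\Omega-\Omega(\gL+\gl+\mu))$. For $\gl$
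outside finitely many hyperplanes these polynomials in $\Omega$ are pairwise coprime. Hence the
sum of the terms with a given $\mu$ is smooth on $X$. It vanishes by (S5).\qed

\begin{prop}\label{p:E}
\begin{enumerate}
\item[\rm(a)] If $D$ is covariant, then $DE^\circ(\gl)=E^\circ(\gl)D[\gl]$ and
$\cF(Df)(\gl)=D[\gl]\cF f(\gl)$.
\item[\rm(b)] There are meromorphic $C(s:\gl)\in\End(\oC)$, with poles on real root hyperplanes,
such that $E_{+,st}(\gl)=E_{+,s}(t\gl)C(t:\gl)$ and $\cF f(s\gl)=C(s:\gl)\cF f(\gl)$ for
$s,t\in W$.
\item[\rm(c)] Let $\gl\in{}^*\fa_{Q\C}^*$ and $\nu\in\fa_{Q\C}^*$. The leading coefficient of
$E_+(\gl+\nu)$ along $Q$ is $E_+^Q(\gl)$. For $t\in W_Q$ we have $C(t:\gl+\nu)=C^Q(t:\gl)$.
\item[\rm(d)] For $f\in C_c^\infty$ we have $f=\int_{\gl_*+i\fa^*}E_+(\gl)\cF f(\gl)\,d\gl$ on
$X_+$.
\end{enumerate}
\end{prop}
\proof Since $J^{-1}$ is a finite sum, $E_{+,s}(\gl)$ is a finite sum
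$\sum_\mu E_+(s(\gl+\mu))T_{s,\mu}(\gl)$. By Lemma \ref{l:Phi}, $DE_+(\gl)=E_+(\gl)D[\gl]$. So
Lemma \ref{l:van} applies to $DE^\circ(\gl)-E^\circ(\gl)D[\gl]$. This gives the first part of (a),
and the second follows by transposition.

For $D=\Omega$ we find that $T_{s,\mu}=0$ if $\mu\ne0$. Put $C(s:\gl)=T_{s,0}(\gl)$. Lemma
\ref{l:van}, applied to $E^\circ(t^{-1}\gl)-E^\circ(\gl)C(t:t^{-1}\gl)$, gives the first equation
in (b). Comparing the two expressions for $E_{+,s}$ in terms of $e_+$, we obtain
\begin{equation}\label{e:cJ}
c(s:\gl+\mu)J_\mu(\gl)=J_{s\mu}(s\gl)\,C(s:\gl).
\end{equation}
Let finite sums in $\A$ act on meromorphic functions of $\gl$, with $T(\partial)$ acting by
multiplication and $a^\mu$ by $\varphi\mapsto\varphi(\dv-\mu)$. The definition of $\cF$ reads
$$
\cF f=\check J^t\cF_0\tilde f=J^{-1}\cF_0\tilde f .
$$
Equation (\ref{e:cJ}) says that $J$ intertwines the operators defined by
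$(S\varphi)(s\gl)=C(s:\gl)\varphi(\gl)$ and $(S_0\varphi)(s\gl)=c(s:\gl)\varphi(\gl)$. Since $S_0$
fixes $\cF_0\tilde f$, the operator $S$ fixes $\cF f$. This proves (b). By Cauchy's theorem, the
trivialization of the integral in (d) is $\int e_+(\gl)(J\cF f)(\gl)\,d\gl$. So (d) follows from
(S4).

The first part of (c) follows from Lemma \ref{l:rad}(b) and the uniqueness of $\Phi^Q$. Fix a
generic $\nu$. For $\gl$ outside a locally finite union of hyperplanes, $\nu$ is a leading
exponent of $E^\circ(\gl+\nu)$ along $Q$, with coefficient
$\sum_{t\in W_Q}E_+^Q(t\gl)C(t:\gl+\nu)$. This coefficient is smooth on $X_Q$ by (S6). By Lemma
\ref{l:van} for $X_Q$ it equals $E^{Q\circ}(\gl)$.\qed

A general algebraic $\eta$ is the image of an $H$-projection in some $F$. This projection is a
covariant operator. By (a) and Lemma \ref{l:Phi}, all the objects above restrict to $\eta$ and do
not depend on the choice of $F$. Proposition \ref{p:E} holds for them.

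\section{Induction of relations}\label{s:ind}
\begin{prop}\label{p:ind}
Let $\cL$ be a Laurent functional on ${}^*\fa_{Q\C}^*$. If $\cL[E_+^Q]=0$, then
$\cL[E_{+,s}(\dv+\nu)]=0$ for all $s\in W^Q$, as a meromorphic identity in $\nu\in\fa_{Q\C}^*$.
\end{prop}
\proof We may assume that $\eta=F|_H$ and that $\nu$ is generic. Put $f=\cL[E_+(\dv+\nu)]$. There
is a polynomial $q\ne0$, independent of $\nu$, with $q(\Omega-\inp\nu\nu)f=0$. The exponents of
$f$ have the form $\gl_0+\nu-\xi$, with $\gl_0$ in the support of $\cL$ and $\xi\in\N\gD$. By the
hypothesis and Proposition \ref{p:E}(c), $\xi|_{\fa_Q}\neq0$. At a leading exponent, the
coefficient of highest degree in $\log a$ is annihilated by
$q(\Omega[\gl_0-\xi]-2\inp\nu\xi)$. This operator is invertible for generic $\nu$. Hence $f=0$.

For $\zeta\in\fa_Q^*$ define the Laurent functional
$$
\cL_\zeta[\varphi]=\sum_{\mu|_{\fa_Q}=\zeta}\cL[\varphi(\dv+\mu-\zeta)J_\mu(\dv+\nu)].
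$$
The trivialization of $\cL[E_{+,s}(\dv+\nu)]$ is the finite sum
$\sum_\zeta\cL_\zeta[e_{+,s}(\dv+\nu+\zeta)]$. For $s=1$ we have shown that this sum is zero. Its
terms belong to different generalized eigenvalues of the scalar Casimir operator, as $\nu$ is
generic. So each term vanishes, and so does its leading coefficient $\cL_\zeta[e_+^Q]$. By (S7)
each term vanishes for every $s\in W^Q$.\qed

For $\phi=\cL[E_+^Q]$ we may therefore define
\begin{equation}\label{e:EQ}
E_Q(\phi:\nu)=\sum_{s\in W^Q}\cL[E_{+,s}(\dv+\nu)].
\end{equation}
This is linear in $\phi$, and its coefficient of exponent $\nu$ along $Q$ is $\phi$. A section
$\cL[E^{Q\circ}]=\sum_t\cL[E_+^Q(t\dv)C^Q(t:\dv)]$ also has the required form. By Proposition
\ref{p:E}(b),(c) and $W=W^QW_Q$,
\begin{equation}\label{e:EQsm}
E_Q(\cL[E^{Q\circ}]:\nu)=\cL[E^\circ(\dv+\nu)].
\end{equation}

Let $\cT_Q$ be the space of sections over $X_Q$ that can be written both as $\cL[E^{Q\circ}]$ and
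as $\cL'[E_+^Q]$, with $\cL'$ supported in $-\R_{\ge0}\gD_Q$. Its elements are smooth and
$\fZ(\fm_Q)$-finite, with real infinitesimal characters. It is stable under $\fZ(\fm_Q)$. By Lemma
\ref{l:rad}(b),
\begin{equation}\label{e:zEQ}
zE_Q(\phi:\nu)=E_Q(z_\nu\phi:\nu)\qquad(z\in\fZ),
\end{equation}
where $z_\nu\in\fZ(\fm_Q)$ is the Harish-Chandra image of $z$ evaluated at $\nu$.

\section{Tempered estimates}\label{s:est}
The exponents control a section only away from the walls of $A^+$. The next lemma, a uniform
version of the differential equation method of \cite[\S4.3]{Wal}, removes this restriction.

\begin{lemma}\label{l:est}
For $\nu$ in a subset of $\fa_\C^*$, let $f_\nu$ be a linear map from a fixed finite dimensional
space to the smooth spherical sections. Assume that there are $r,\gd_0\in\R$ such that
\begin{enumerate}
\item[\rm(a)] for $z\in\fZ$ we have $zf_\nu=f_\nu z_\nu$, with $z_\nu$ an endomorphism
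polynomial in $\nu$;
\item[\rm(b)] $|u^Lf_\nu|(x)\le C_u(1+|\nu|)^{n_u}e^{r|x|}$ for all $u\in U(\fg)$;
\item[\rm(c)] $\Re\zeta(\varpi_\ga)\le\gd_0$ for all exponents $\zeta$ of $f_\nu$ and all
$\ga\in\gD$.
\end{enumerate}
Let $\gd>\gd_0$ and $\beta_\gd=\gd\sum_{\ga\in\gD}\ga$. Then for each covariant $D$ there are
$C,n$ with
$$
\|Df_\nu(av)\|\le C(1+|\nu|)^na^{\beta_\gd-\rho}\qquad(a\in\overline{A^+},\ v\in N).
$$
\end{lemma}
\proof By (\ref{e:basic}), the right gradient of a section is bounded on $\overline{A^+}N$ by the
section and its left gradient. So it suffices to treat left derivatives. Call $\beta\in\fa^*$ a
rate if every $u^Lf_\nu(av)$ is $O((1+|\nu|)^{n_u}a^{\beta-\rho})$. By (b) rates exist. Let
$\beta$ be one, and suppose $b:=\beta(\varpi_\ga)>\gd$. It suffices to show that the coefficient
$b$ of $\ga$ in $\beta$ may be lowered to $b'=\max(b-\frac12,\gd)$.

Let $Q$ have $\fa_Q=\R\varpi_\ga$. Since $\varpi_\ga$ is integral over the Harish-Chandra image of
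$\fZ$, there is a monic relation $\sum_kz_k\varpi_\ga^k\in U(\fg)\fn_Q$. Put
$q_\nu(T)=\det\sum_kT^kz_{k,\nu}$. This monic polynomial has coefficients polynomial in $\nu$. By
Cramer's rule, $q_\nu(\varpi_\ga^L)u^Lf_\nu$ is a combination of terms $Z^Lu_1^Lf_\nu$ with
$Z\in\fn_Q$, with matrix coefficients polynomial in $\nu$. By (\ref{e:basic}) each such term obeys
the estimate with rate $\beta-\ga$.

Write $a\in A^+$ as $a'\exp(t\varpi_\ga)$ with $\ga(\log a')=0$, and put
$y(t)=a^\rho u^Lf_\nu(av)$. Let $B$ stand for bounds of the form $C(1+|\nu|)^n(a')^\beta$. We have
shown that $\prod_{k=1}^m(\partial_t-r_k)y$ is bounded by $Be^{(b-1)t}$, where the $r_k$ grow
polynomially in $\nu$. The derivatives of $y$ at $0$ are bounded by $B$. Choose $c$ with
$\max(b-1,\gd_0)<c\le b'$ whose distance from all $\Re r_k$ is at least a fixed positive number.
By (c), (S1) and Lemma \ref{l:rad}(a), all derivatives of $y$ are $O(e^{ct})$, with constants that
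may depend on $\nu$ and $a'$.

Now remove the factors one at a time. Suppose $\|(\partial_t-r_k)y_1\|\le Be^{ct}$, where $y_1$ is
obtained from $y$ by applying some of the other factors. Integrate from $0$ if $\Re r_k<c$, and
from $\infty$ if $\Re r_k>c$. In the second case the bound $O(e^{ct})$ shows that there is no
boundary term. In both cases $\|y_1\|\le Be^{ct}$. Finally $\|y\|\le Be^{b't}$. The estimate
extends to $\overline{A^+}$ by continuity.\qed

\begin{cor}\label{c:L2}
A smooth $\fZ$-finite spherical section $f$ is square integrable if and only if
$\Re\zeta(\varpi_\ga)<0$ for all its exponents $\zeta$ and all $\ga$. In that case there is a
$\gd>0$ with $|Df|(x)=O(e^{-\rho(x)-\gd|x|})$ for all covariant $D$.
\end{cor}
\proof If the inequalities hold, the estimate follows from the lemma and (S1). Conversely, if $f$
is square integrable, then $t\mapsto f\dn(a'\exp t\varpi_\ga)$ is square integrable for almost all
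$a'$. The terms of its expansion whose exponents have non-negative real part must vanish. Their
coefficients are analytic in $a'$, hence zero.\qed

\begin{prop}\label{p:temp}
Let $\phi\in\cT_Q$. Then $E_Q(\phi:\nu)$ is smooth on $X$, and there is a product $p$ of linear
forms $\inp\nu\ga$, $\ga\in\Sigma\setminus\Sigma_Q$, with the following property. For each $\gd>0$
there is an $\epsilon>0$ such that $p(\nu)E_Q(\phi:\nu)$ is holomorphic for $|\Re\nu|<\epsilon$
and satisfies there, for all covariant $D$,
$$
|p(\nu)DE_Q(\phi:\nu)|(x)\le C_D(1+|\nu|)^{n_D}e^{-\rho(x)+\gd|x|}.
$$
\end{prop}
\proof By (\ref{e:EQsm}) the section is smooth and its poles lie on real root hyperplanes. Those
near $i\fa_Q^*$ pass through $0$, and they determine $p$. Apply Lemma \ref{l:est} to
$p(\nu)E_Q(\dv:\nu)$ on the space $\fZ(\fm_Q)\phi$, for $p(\nu)\neq0$. Condition (a) is
(\ref{e:zEQ}). Condition (b) follows from (\ref{e:EQsm}), (S3) and Cauchy's inequalities. By
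(\ref{e:EQ}) the exponents lie in $W\nu-\R_{\ge0}\gD$, since $s\gD_Q\subset\Sigma^+$ for
$s\in W^Q$. This gives (c), with $\gd_0$ small.\qed

\section{The Plancherel formula}\label{s:pl}
Define the {\em discrete term} of $X_Q$ and the residual operators on $X$ by
\begin{align}
\kappa_Q(x,y)&=R_Q\big[E_+^Q(\dv:x)\,\check E^{Q\circ}(-\dv:y)^t\big],\nonumber\\
K_Q(\nu)f&=R_Q\Big[\sum_{s\in W^Q}E_+(s(\dv+\nu))\,\cF f(s(\dv+\nu))\Big].\label{e:KQ}
\end{align}
By Proposition \ref{p:E}(d) and (R), every $f\in C_c^\infty$ satisfies, on $X_+$,
\begin{equation}\label{e:inv}
f=\sum_Qt_Q\int_{\epsilon_Q+i\fa_Q^*}K_Q(\nu)f\,d\nu .
\end{equation}

By the Leibniz rule there are finitely many Laurent functionals $\cL_i,\cL_i'$, with $\cL_i$
supported in $-\R_{\ge0}\gD_Q$, such that
$R_Q[\varphi(\dv)\psi(-\dv)^t]=\sum_i\cL_i[\varphi]\otimes\cL_i'[\psi]$ for all $\varphi,\psi$
with given denominators. Hence $\kappa_Q=\sum_i\cL_i[E_+^Q]\otimes\cL_i'[\check E^{Q\circ}]$.
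By Proposition \ref{p:E}(b), the kernel of $K_Q(\nu)$ is obtained in the same way from
$\varphi=\sum_{s\in W^Q}E_{+,s}(\dv+\nu)$ and $\psi=\check E^\circ(\dv-\nu)$. By (\ref{e:EQ}) and
(\ref{e:EQsm}) this kernel is
\begin{equation}\label{e:prod}
K_Q(\nu)=\big(E_Q(\dv:\nu)\otimes\check E_Q(\dv:-\nu)\big)\,\kappa_Q .
\end{equation}

\begin{lemma}\label{l:sym}
The transpose of $\check\kappa_Q$ is $\kappa_Q$. In particular,
$\kappa_Q\in\cT_Q\otimes\check\cT_Q$.
\end{lemma}
\proof The statement concerns $X_Q$ only. By induction on $\dim\fa$ we may assume it for
$Q\ne G$ and prove it for $G$. Let $Q\ne G$. By (\ref{e:prod}), the transpose of
$\check K_Q(\nu)$ is $K_Q(-\nu)$. Let $s=w_0w_{0,Q}$, where $w_0$ and $w_{0,Q}$ are the longest
elements of $W$ and $W_Q$, and define $Q'$ by $\gD_{Q'}=s\gD_Q$. Then $W^{Q'}s=W^Q$, and $s$
carries $R_Q$ to $R_{Q'}$. So (\ref{e:KQ}) gives $K_Q(-\nu)=K_{Q'}(-s\nu)$. Also
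$-s\fa_Q^{*+}=\fa_{Q'}^{*+}$ and $t_Q=t_{Q'}$.

Now let $f,\check f$ have compact support in $X_+$, and compute $\inp f{\check f}$ by applying
(\ref{e:inv}) first to $f$ and then to $\check f$. The term of $Q$ in the second formula equals the
term of $Q'$ in the first. Since $Q\mapsto Q'$ is a permutation, the terms of $G$ agree as well.
The last assertion follows by applying the description of $\kappa_Q$ above to both $\kappa_Q$ and
$\check\kappa_Q$.\qed

Write $\kappa_Q=\sum_i\phi_{Q,i}\otimes\check\phi_{Q,i}$, with both families linearly independent.
By Proposition \ref{p:E}(a) the operator with kernel $\kappa_Q$ commutes with $\fZ(\fm_Q)$. So we
may assume that $\phi_{Q,i}$ has a generalized infinitesimal character $\gL_{Q,i}$, real and
orthogonal to $\fa_Q$, and that $\check\phi_{Q,i}$ has $-\gL_{Q,i}$. Then $E_Q(\phi_{Q,i}:\nu)$
has the character $\gL_{Q,i}+\nu$. The characters $\gL_{Q,i}$ of $\fZ$ with $Q\ne G$ are called
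{\em thresholds}. They lie on walls.

\begin{thm}\label{t:pl}{\rm (Plancherel formula)}
Let $\eta$ be algebraic. The sections $\phi_{Q,i}$ and $\check\phi_{Q,i}$ are tempered, and their
Eisenstein integrals satisfy Proposition \ref{p:temp}. Moreover:
\begin{enumerate}
\item[\rm(a)] For every compactly supported smooth spherical section $f$ and all small
$\epsilon_Q\in\fa_Q^{*+}$ we have, on all of $X$ and with absolute convergence,
$$
f=\sum_Qt_Q\int_{\epsilon_Q+i\fa_Q^*}\sum_iE_Q(\phi_{Q,i}:\nu)\,
\inp f{\check E_Q(\check\phi_{Q,i}:-\nu)}\,d\nu .
$$
\item[\rm(b)] The integrand $K_Q(\nu)f$ commutes with all covariant operators. In particular, as
$\tau$ varies, it defines a $(\fg,K)$-homomorphism on $K$-finite sections.
\item[\rm(c)] Every square integrable smooth $\fZ$-finite spherical section $\phi$ satisfies
$\phi=\sum_i\inp\phi{\check\phi_{G,i}}\phi_{G,i}$. Thus these sections form a finite dimensional
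space and have real infinitesimal characters.
\item[\rm(d)] If $\gL$ is not a threshold, then the $\phi_{G,i}$ and $\check\phi_{G,i}$ with
$\gL_{G,i}\in W_\fc\gL$ are dual bases of the square integrable spherical sections with
generalized infinitesimal characters $\gL$ and $-\gL$.
\end{enumerate}
\end{thm}
\proof The first assertion follows from Lemma \ref{l:sym} and Proposition \ref{p:temp}, applied to
$X_Q$ and to $X$. On $X_+$, formula (a) is (\ref{e:inv}) combined with (\ref{e:prod}). The scalar
factors decrease rapidly on the contours, by (\ref{e:EQsm}) and (S3). By Proposition \ref{p:temp}
both sides are continuous on $X$, and (a) follows. Part (b) follows from (\ref{e:KQ}), Lemma
\ref{l:Phi} and Proposition \ref{p:E}(a).

Let $\check\phi$ be square integrable and $\fZ$-finite. By Corollary \ref{c:L2} and Proposition
\ref{p:temp} we may pair (a) with $\check\phi$ under the integral sign, if the $\epsilon_Q$ are
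small, and we may integrate by parts. For $Q\ne G$ and generic $\nu$, the sections
$E_Q(\phi_{Q,i}:\nu)$ and $\check\phi$ belong to different generalized eigenvalues of $\Omega$. So
they pair to zero. As $f$ is arbitrary,
$\check\phi=\sum_i\inp{\phi_{G,i}}{\check\phi}\check\phi_{G,i}$. By Lemma \ref{l:sym}, this is (c)
for the dual data, and (c) follows by exchanging the data.

For (d), suppose that $\phi=\phi_{G,i}$ is not square integrable. Its exponents lie in
$-\R_{\ge0}\gD$. By Corollary \ref{c:L2} one of them vanishes on $\fa_Q$ for some $Q\ne G$. Choose
$Q$ minimal with this property. Then $0$ is a leading exponent along $Q$. Its coefficient is a
polynomial on $\fa_Q$ with values in the smooth sections over $X_Q$, by (S6). Let $\psi\ne0$ be a
coefficient of highest degree. By Lemma \ref{l:rad}(b), $\psi$ is annihilated by $z_\nu|_{\nu=0}$
whenever $z\phi=0$. Hence $\psi$ is $\fZ(\fm_Q)$-finite, with characters in $W_\fc\gL_{G,i}$. By
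the minimality of $Q$ and Corollary \ref{c:L2}, it is square integrable. By (c) for $X_Q$, the
character $\gL_{G,i}$ is a threshold. The same argument applies to $\check\phi_{G,i}$. Now (d)
follows from (c) and linear independence.\qed

\begin{rem}\label{r:ds}
Let $G=SL(2,\R)$, let $H$ be the positive diagonal subgroup, and let $\tau$ and $\eta$ be
characters occurring in $\C^2$. This is the case of spinors. Up to constants, the radial Casimir
operator on $K\backslash X=\R$ is
$$
\partial_t^2+\frac{1\pm2i\sinh t}{4\cosh^2t}.
$$
The eigenvalue equation is hypergeometric, with transmission coefficient
$\Gamma(\gl)\Gamma(\gl+1)/\Gamma(\gl+\frac12)^2$. Thus $E^\circ$ has a pole at $\gl=0$, and
$\kappa_G$ contains half the residue there. This term is tempered but not square integrable.
\end{rem}

\section{Existence of discrete series}\label{s:ds}
In this section $G$ is connected semisimple with finite center, and $H$ is connected. Let $G_\C$
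be the simply connected group with Lie algebra $\fg_\C$. Let $U$ be its compact form, with
$i\fu=i\fk+\fp$, and let $g\mapsto g^*$ be the corresponding anti-involution. The
orthocomplement of $\fs$ in $i\fu$ is denoted by $\fs^\perp$.

\begin{thm}\label{t:ex}
Let $F$ be an irreducible finite dimensional representation of $G$, with infinitesimal character
$\gL\in\fc_\R$. Assume that $\gL$ is not on a wall and that $\Ad(U)\gL$ meets $\fs^\perp$. Then
the bundle of $F^*$-valued differential forms on $X$ has discrete series on which $\fZ$ acts
by $\gL$.
\end{thm}
The proof uses two lemmas. Let $\fd=\fg_\C\oplus\fg_\C$ act on $C^\infty(G)$ by $-Z_1^L+Z_2^R$ and
on $\End F$ by $T\mapsto Z_1T-TZ_2$. Consider the Lie algebra cochains of $\fd$ with values in
$C^\infty(G)\otimes\End F$. The cochains relative to $K\times H$ are the spherical sections for
$$
\tau=\wedge\fp^*\otimes F,\qquad\eta=\wedge\fq^*\otimes F^*,
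$$
and on them the differential $d$ is a covariant operator.

Regard $S=\exp\fs$ as a subset of both $G$ and $G_\C$. A {\em lift} is a smooth map
$\gamma=(g_1,g_2):S\to G_\C\times G_\C$ with $g_1(x)g_2(x)^{-1}=x$. Put
$\omega=-(dg_1\,g_1^{-1},dg_2\,g_2^{-1})$, a $\fd$-valued $1$-form on $S$. For any cochain $c$,
relative or not, define the $\End F$-valued form
$$
\gamma^*c=F(g_1)^{-1}\,c(x)(\omega,\dots,\omega)\,F(g_2).
$$
Then $\gamma^*$ commutes with $d$. In degree $0$ this follows by differentiating $x=g_1g_2^{-1}$.
In higher degrees it then follows from the Maurer--Cartan equation
$d\omega=-\frac12[\omega,\omega]$.

Poincar\'e duals of symmetric subspaces were related to the scalar discrete series by Tong and
Wang \cite{TW}. We use a compactly supported one.

\begin{lemma}\label{l:thom}
There is a relative cocycle $c$ of degree $\dim\fs$, with compact support in $X$, such that
$\int_S\gamma^*c={\rm Id}_F$ for every lift $\gamma$.
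\end{lemma}
\proof For trivial coefficients, the formula $c_0(g_1g_2^{-1})(\omega,\dots,\omega)$ identifies
relative cochains with $G$-invariant forms on $K\backslash G\times H\backslash G$. This manifold
is the homogeneous vector bundle with fiber $\fs$ over $(K\cap H)\backslash G$. As $K\cap H$ is
compact and connected, the bundle has an invariant orientation, metric and connection. So it has
an invariant Thom form $c_0$ with compact vertical support \cite{MQ}. The lift $(x,1)$
parametrizes a fiber, and therefore $\int_S\gamma^*c_0=1$ for this lift. All lifts are homotopic,
since $S$ is contractible and $G_\C$ is connected. Stokes' theorem on $S\times[0,1]$ gives the
same value for each of them. Finally, the function $g\mapsto F(g)$ is $\fd$-invariant. Hence
$c(g)=c_0(g)F(g)$ is a cocycle, and $\gamma^*c=(\gamma^*c_0)\,{\rm Id}_F$.\qed

Choose $\xi\in\Ad(U)\gL\cap\fs^\perp$. It is regular, so it is dominant for a unique Iwasawa
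decomposition $G_\C=N_1A_1U$ with $\xi\in\fa_1$. Let $\rho_1$ be half the sum of the positive
roots, counted without multiplicity. Then $\xi-\rho_1$ is the highest weight of $F$. Let $v$ be a
unit highest weight vector. Put $B=N_1A_1$, and extend the characters of $A_1$ to $B$.

Each $x\in S$ is uniquely $b^*b$ with $b\in B$. This identifies $S$ with a closed submanifold $S'$
of $B$, to which we restrict a left invariant metric. From now on $\gamma$ is the lift
$(b^*,b^{-1})$. Its form $\omega=(-(b^{-1}db)^*,b^{-1}db)$ is bounded. Hence the scalar form
$\omega_c:=\inp{(\gamma^*c)v}v$ satisfies
\begin{equation}\label{e:om}
|\omega_c(b)|\le C\,b^{2\rho_1-2\xi}\,\|c(b^*b)\| .
\end{equation}

\begin{lemma}\label{l:int}
There are $\gd,C>0$ such that $\int_{S'}|\omega_c|\le C$ for every cochain with
$\|c(x)\|\le e^{-\rho(x)+\gd|x|}$ on $S$.
\end{lemma}
\proof First we show that no $Y\in\fs\setminus\{0\}$ commutes with $\xi$. Otherwise we may
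conjugate both by $K\cap H$ and assume $Y\in\fa$. Then $\xi$ commutes with the span of the facet of
$Y$, hence with a $W$-conjugate of some $\varpi_\ga$. It is also orthogonal to this element.
Conjugating $\xi$ into $\fc_\R$ within the centralizer of this element, we find that $\gL$ is on
a wall.

Next we use the convexity argument of Kempf and Ness \cite{KN}. Let $v_\xi$ be a unit highest
weight vector of weight $\xi$, in a finite dimensional representation of $G_\C$. If $b^*b=e^Y$,
then $b^{2\xi}=\inp{e^Yv_\xi}{v_\xi}$. For $Y\in\fs\setminus\{0\}$ the function
$t\mapsto\log\inp{e^{tY}v_\xi}{v_\xi}$ is convex. It vanishes at $0$, where its derivative is
$\inp\xi Y=0$. It is strictly convex unless $v_\xi$ is an eigenvector of $Y$. As $\xi$ is regular
and $Y=Y^*$, that would force $Y\in\fa_1$, which we have excluded. So the function is positive at
$t=1$. By compactness of the unit sphere and convexity, there is a $\gd>0$ with
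$b^{-2\xi}\le Ce^{-2\gd|Y|}$ on $S'$.

By (\ref{e:om}) it remains to show that $\int_{S'}h<\infty$, where $h$ is defined on all of $B$ by
$$
h(b)=b^{2\rho_1}e^{-\rho(Y^+)-\gd|Y|},\qquad b^*b=e^Y,\quad Y\in i\fu .
$$
Left Haar measure on $B$ is the invariant measure on $G_\C/U$. The $U$-average of $b^{2\rho_1}$ is
Harish-Chandra's function $\Xi$ for $G_\C$, which is $O((1+|Y|)^ne^{-\rho(Y^+)})$. The density in
polar coordinates is $O(e^{2\rho(Y^+)})$. Thus $\int_Bh\,db<\infty$.

Let $V$ be a compact semialgebraic neighborhood of $1$ in $B$. For $b_0\in B$, the set
$b_0^{-1}S'\cap V$ is cut out by the equations $\gs(y)=\theta(y)=y^{-1}$ for $y=b^*b_0^*b_0b$,
where $\gs$ and $\theta$ are extended holomorphically. These sets form a semialgebraic family of
subsets of $V$ of dimension at most $\dim\fs$. By the Cauchy--Crofton formula their volumes are
uniformly bounded \cite[Ch.\ 5]{YC}. Also $h(b_0b)\le Ch(b_0)$ for $b\in V$. By Fubini's theorem,
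$$
\int_{S'}h\le C\int_Bh(b_0)\,{\rm vol}(S'\cap b_0V)\,db_0<\infty .
$$
\qed

\noindent{\bf Proof of Theorem \ref{t:ex}:}\ \ Let $\gd$ be as in Lemma \ref{l:int}. Call a
cochain moderate if all left and right derivatives of its components are $O(e^{-\rho(x)+\gd|x|})$
on $S$. For a moderate cochain $c'$ of degree $\dim\fs$ put $\ell(c')=\int_{S'}\omega_{c'}$. If
$\beta$ is moderate, then $\omega_\beta$ and $d\omega_\beta=\omega_{d\beta}$ are integrable on the
complete manifold $S'$. Stokes' theorem, with cut-off functions of small gradient, gives
$\ell(d\beta)=0$.

The moderate cochains are the cochains with values in ${\cal V}\otimes\End F$, for a
$\fd$-submodule $\cal V$ of $C^\infty(G)$. By Wigner's lemma \cite[I.4.1]{BW}, $z\in\fZ$ acts on
their cohomology by $z(\gL)$. Therefore $\ell$ vanishes on every moderate cocycle that is
annihilated by some $z$ with $z(\gL)\ne0$.

Now apply Theorem \ref{t:pl} to the cocycle $c$ of Lemma \ref{l:thom}. By part (b), each
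$K_Q(\nu)c$ is a cocycle of degree $\dim\fs$. If the $\epsilon_Q$ are small, it is moderate, with
bounds that decrease rapidly in $\nu$. By Lemma \ref{l:int} and Fubini's theorem,
$$
1=\ell(c)=\sum_Qt_Q\int_{\epsilon_Q+i\fa_Q^*}\ell(K_Q(\nu)c)\,d\nu .
$$
If $Q\ne G$, then for almost all $\nu$ none of the characters $\gL_{Q,i}+\nu$ is conjugate to
$\gL$, so the integrand is zero. Hence $\ell(K_Gc)=1$, and some $\gL_{G,i}$ is conjugate to $\gL$.
Since $\gL$ is not on a wall, it is not a threshold. By Theorem \ref{t:pl}(d) the section
$\phi_{G,i}$ is square integrable, and the space $\fZ\phi_{G,i}$ contains a joint eigenvector.\qed

\begin{thm}\label{t:crit}{\rm (Existence theorem)}
The following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] The bundle of some finite dimensional representation of $H$ has discrete series.
\item[\rm(b)] For infinitely many irreducible $F$, the bundle of $F^*$-valued forms has discrete
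series.
\item[\rm(c)] Each simple ideal $\fg_1$ of $\fg$ on which $\gs=\theta$ satisfies
$\rk\fg_1=\rk(\fg_1\cap\fk)$.
\end{enumerate}
\end{thm}
\proof Clearly (b) implies (a). Assume (a), and let $f\ne0$ be a square integrable $\fZ$-finite
spherical section. Let $G_1$ be the connected subgroup belonging to an ideal as in (c). By
Fubini's theorem there is an $x$ in the complementary factor such that $g\mapsto f(gx)$ is a
non-zero square integrable function on $G_1$. It is $\fZ(\fg_1)$-finite and $K\cap G_1$-finite on
both sides. So $G_1$ has discrete series, and (c) follows from Harish-Chandra's criterion
\cite{HC}.

Assume (c). We claim that some $\xi\in\fs^\perp$ has trivial centralizer in $\fs$. For this we may
assume that $\fg$ has no proper non-zero $\gs$-stable ideal. If $\gs=\theta$, take a regular
element of $i\fk$. Let $\gs\ne\theta$ and $Y\in\fa\setminus\{0\}$. Let $n^\pm$ be the dimension of
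the $\pm1$ eigenspace of $\gs\theta$ in the sum of the positive eigenspaces of $\ad Y$. The $-1$
eigenspace of $\gs\theta$ in $\fg$ generates, as a Lie algebra, a non-zero $\gs$-stable ideal. So
$Y$ does not centralize it, and $n^->0$.

The centralizer of $Y$ has codimension $2n^++2n^-$ in $i\fu$, and codimension $n^+$ in both $\fs$
and $\fk\cap\fh$. It therefore has codimension $n^++2n^-$ in $\fs^\perp$. The union of its
$K\cap H$-conjugates has codimension at least $2n^->0$ in $\fs^\perp$. Every element of $\fs$ is
$K\cap H$-conjugate into $\fa$, and only finitely many centralizers occur for $Y\in\fa$. This
proves the claim.

For such $\xi$, the orthocomplement of $[\fu,\xi]+\fs^\perp$ is the centralizer of $\xi$ in $\fs$,
which is zero. So the map $U\times\fs^\perp\to i\fu$ is a submersion at $(1,\xi)$, and the
$W_\fc$-invariant cone $\fc_\R\cap\Ad(U)\fs^\perp$ has non-empty interior. It contains arbitrarily
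large balls in the dominant chamber that avoid the walls. Hence infinitely many irreducible
representations of $\Ad(G)$ satisfy the hypotheses of Theorem \ref{t:ex}.\qed

\begin{rem}
Let $X=SL(2,\C)$, with $G=SL(2,\C)\times SL(2,\C)$. Then $i\fu=(\R^3)^4$ and
$\fs=\{(Y,-Y,-Y,Y)\}$. The character $\gL$ is a quadruple of positive integers $n_i$. It avoids the
walls if no sum $\pm n_1\pm n_2\pm n_3\pm n_4$ is zero. Its orbit meets $\fs^\perp$ if the $n_i$
are the side lengths of a closed quadrilateral. The case $(2,1,1,1)$ shows that the $\C^2$-valued
forms on $SL(2,\C)$ have discrete series, although the functions have none. We do not know whether
the orbit condition of Theorem \ref{t:ex} is also necessary in general.
\end{rem}

\end{document}
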